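# The sharp Pólya-type inequality for arbitrary magnetic fields in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Dirichlet eigenvalues of the magnetic Laplacian on a planar open set $\Omega$ of finite area satisfy $\lambda_k\geq 2\pi k/|\Omega|$ for every magnetic field. The constant is optimal on each such set, and was previously known to be valid only for homogeneous fields. We also prove a sharp version for Schrödinger operators with matrix-valued gauge fields and potentials.

---

In a homogeneous magnetic field, the Dirichlet eigenvalues $\lambda_1\leq\lambda_2\leq\dots$ of $(-i\nabla-A)^2$ on a planar open set $\Omega$ obey the bound [5]
$$
\lambda_k\geq\frac{2\pi k}{|\Omega|}\,.
$$
Frank, Loss and Weidl [8] proved that $2\pi$ cannot be increased, so that Pólya's conjectured bound $4\pi k/|\Omega|$ fails for magnetic operators. These results rely on the explicit Landau levels, and the optimal constant for variable fields has remained unknown. Here we determine it. All operators below are defined by closing their quadratic forms on smooth, compactly supported functions.

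**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be a nonempty open set of finite area and let $A\in L^2_{\mathrm{loc}}(\Omega;\mathbb R^2)$. Then $(-i\nabla-A)^2$ has discrete spectrum in $L^2(\Omega)$, and its eigenvalues satisfy*
$$
\lambda_k\geq\frac{2\pi k}{|\Omega|}\,,\qquad k\geq1\,.
$$
*For each such $\Omega$, no larger constant is valid for all $A$ and $k$.*

Equality is approached in a strong homogeneous field. Thus no magnetic field places more states per unit area below a given energy than a filled lowest Landau level does.

The theorem is the case $\gamma=0$ of a more general problem: to find the smallest $R_\gamma$ for which
$$
\sum_{\lambda_k<\lambda}(\lambda-\lambda_k)^\gamma\leq R_\gamma\,\frac{|\Omega|\,\lambda^{\gamma+1}}{4\pi(\gamma+1)}
$$
holds for all $\Omega$, $A$ and $\lambda>0$. Weyl's law and the lowest Landau level give
$$
R_\gamma\geq\max\Big\{1,\;2\Big(\frac{\gamma}{\gamma+1}\Big)^\gamma\Big\}\,.
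$$
If only homogeneous fields are admitted, this lower bound is the exact value, by Erdős, Loss and Vougalter [5] for $\gamma\geq1$ and by [8] for $0\leq\gamma<1$.

For $A=0$, Theorem 1 follows from the inequality of Berezin [3] and Li and Yau [12]. In that case better constants are now available [17, 19]. Pólya's conjecture itself is known for tiling domains [14], for the disk [6] and, by recent work of Tang and Wang [18], for bounded simply connected planar domains.

For arbitrary fields, $R_\gamma$ was known only when $\gamma\geq3/2$, where Laptev and Weidl [11] proved that it equals one. The diamagnetic inequality gives $R_0\leq e$; see [7]. To our knowledge, the best earlier estimate is
$$
R_0\leq(5/3)^{3/2}\approx2.152\,,
$$
which follows from the case $\gamma=3/2$. Theorem 1 states that $R_0=2$. The range $0<\gamma<3/2$, which includes the magnetic Li–Yau inequality for eigenvalue sums, is not settled here.

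Our approach resembles the proof by Read and Schulz [15] of the sharp one-dimensional Lieb–Thirring inequality for $\gamma=1$. They take the cumulative mass, used by Benguria and Loss [2] for a single bound state, and replace it by a matrix with values between $0$ and $I$. A scalar two-point inequality then controls all bound states at once, with the one-state constant. Their result has since been extended to all $1/2<\gamma<3/2$ [13]. Inserted into the lifting argument of [11], these inequalities give the bound
$$
R_0\leq2\Big(\frac{2\gamma-1}{2\gamma+1}\Big)^{\gamma-1/2}\Big(1+\frac1\gamma\Big)^\gamma .
$$
The right side decreases to $2$ as $\gamma\to\infty$, but for eigenvalue sums the one-state constant is false beyond $\gamma=3/2$.

We show that it remains true in the limit $\gamma\to\infty$ if eigenvalues are counted rather than summed. To do so, we build an analogous matrix from the logarithmic derivative of a matrix solution. The oscillation theory involved is classical [1, Chapter 10], and a counting bound for operator-valued potentials was lifted to the plane before, in a different setting, by Laptev, Read and Schimmer [10].

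The argument also allows an electric potential and a non-abelian field.

**Theorem 2.** *Let $\Omega\subset\mathbb R^2$ be open. Let $A_1,A_2\in L^2_{\mathrm{loc}}(\Omega)$ and $V\in L^1_{\mathrm{loc}}(\Omega)$ take values in the Hermitian $p\times p$ matrices, with $V$ bounded below. Denote by $N(\lambda)$ the rank of the spectral projection of $(-i\nabla-A)^2+V$ on $(-\infty,\lambda]$. Then, for all $t>0$ and $\lambda\in\mathbb R$,*
$$
N(\lambda)\leq\frac1{2\pi e\,t}\int_\Omega\operatorname{tr}e^{t(\lambda-V(x))}\,dx\,.
$$
*The constant is optimal for every $p$.*

This improves by the factor $2/e$ the bound obtained from the heat trace. The proof is given in Section 2.

## 1. Proof of Theorem 1

Let $W$ be a continuous function on $[0,L]$ with values in the Hermitian $n\times n$ matrices. Write $\nu(W)$ for the number of negative eigenvalues of $-d^2/dx^2+W$ with Dirichlet conditions. The main step is the inequality
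$$
\nu(W)\leq\frac1{e\sqrt{\pi t}}\int_0^L\operatorname{tr}e^{-tW(x)}\,dx\,,\qquad t>0\,,\tag{1.1}
$$
whose constant does not depend on $n$ or $L$.

For $n=1$ and one eigenvalue, (1.1) is a dual form of the logarithmic Sobolev inequality [9]; see [4]. On the whole line, with $t=1$, the extremal potential is $W=x^2-1$, and its zero-energy state is $u=\pi^{-1/4}e^{-x^2/2}$. The logarithmic derivative of this state is $r=u'/u=-x$, so its cumulative mass is a function of $r$:
$$
\int_{-\infty}^xu(y)^2\,dy=\frac1{\sqrt\pi}\int_{r(x)}^\infty e^{-s^2}\,ds\,.
$$
The right side makes sense for any potential, and we use it as the new variable.

More generally, let $\theta\geq0$ be continuous with $\int_{\mathbb R}\theta=1$, and put
$$
\Theta(r)=\int_r^\infty\theta(s)\,ds\,.
$$
If $u''=Wu$ is a real scalar solution and $r=u'/u$, then $r'=W-r^2$. The function $a=\Theta(r)$ goes from $0$ to $1$ between consecutive zeros of $u$, and
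$$
a'=\theta(r)(r^2-W)\,.
$$
If the right side is bounded by a function $g(W)$, each nodal interval therefore contributes at least one to $\int g(W)$.

A matrix equation has no nodal intervals. Instead, let $X$ be the $n\times n$ solution of
$$
X''=WX\,,\qquad X(0)=0\,,\qquad X'(0)=I\,.
$$
Wherever $X$ is invertible, define
$$
R=X'X^{-1}\,,\qquad M=\Theta(R)\,.\tag{1.2}
$$
We will see that $R$ is Hermitian, so that $0\leq M\leq I$. The matrix $M$ resembles the cumulative mass matrix of [15]. Each negative eigenvalue forces its trace to gain one unit.

**Lemma 3.** *Let $\theta$ be as above, and let $g$ be a continuous function such that*
$$
\theta(r)(r^2-w)\leq g(w)\,,\qquad r,w\in\mathbb R\,.\tag{1.3}
$$
*Then*
$$
\nu(W)\leq\int_0^L\operatorname{tr}g(W(x))\,dx\,.
$$

*Proof.* Put $Y=X'$ and $m(x)=\dim\ker X(x)$. The matrix $X^*Y-Y^*X$ has derivative zero and vanishes at $0$, so
$$
X^*Y=Y^*X\,.\tag{1.4}
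$$
By uniqueness for the initial value problem, $X(x)v=Y(x)v=0$ implies $v=0$.

We first show that
$$
\nu(W)\leq\sum_{0<x<L}m(x)\,.\tag{1.5}
$$
Let $\mu_1(\ell)\leq\mu_2(\ell)\leq\dots$ be the Dirichlet eigenvalues of $-d^2/dx^2+W$ on $(0,\ell)$. Rescaling to the unit interval shows that they are continuous in $\ell\in(0,L]$. They are positive for small $\ell$, since $\mu_1(\ell)\geq\pi^2/\ell^2-\|W\|_\infty$. Hence, for each $j\leq\nu(W)$, there is $\ell_j\in(0,L)$ with $\mu_j(\ell_j)=0$. The null space of the operator on $(0,\ell)$ consists of the functions $Xv$ with $v\in\ker X(\ell)$. A given $\ell$ thus equals $\ell_j$ for at most $m(\ell)$ indices $j$, which proves (1.5).

Next we describe $R$ near a point $x_0\in[0,L]$. By (1.4),
$$
|(Y-iX)v|^2=|Yv|^2+|Xv|^2\,,
$$
so the polynomial $c\mapsto\det(Y(x_0)-cX(x_0))$ does not vanish at $c=i$. Choose a real number $c$ that is not one of its roots. For $x$ near $x_0$, set
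$$
Z=Y-cX\,,\qquad S=XZ^{-1}\,.
$$
Since $Z^*X$ is Hermitian by (1.4), so is $S=(Z^{-1})^*(Z^*X)Z^{-1}$. Using $YZ^{-1}=I+cS$ and $Z'=WX-cY$, we find
$$
S'=YZ^{-1}-SZ'Z^{-1}=(I+cS)^2-SWS\,.
$$
The kernel of $S(x_0)$ has dimension $m(x_0)$, and the compression of $S'(x_0)$ to this kernel is the identity. By first-order perturbation theory, $m(x_0)$ eigenvalues of $S(x)$ have the form $(x-x_0)+o(|x-x_0|)$. The others converge to the nonzero eigenvalues of $S(x_0)$.

In particular, $X$ is invertible in a punctured neighbourhood of $x_0$. By compactness, it is singular at only finitely many points of $[0,L]$. Moreover, $R=cI+S^{-1}$ is Hermitian. Exactly $m(x_0)$ of its eigenvalues tend to $-\infty$ as $x\uparrow x_0$ and to $+\infty$ as $x\downarrow x_0$, while the others have the same finite limits from both sides.

Since $\Theta(-\infty)=1$ and $\Theta(+\infty)=0$, the function $F=\operatorname{tr}M$ has one-sided limits, and
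$$
F(x_0-)-F(x_0+)=m(x_0)\quad(0<x_0<L)\,,\qquad F(0+)=0\,,\qquad F(L-)\geq0\,.\tag{1.6}
$$
For the middle identity we used $m(0)=n$.

Away from the singular points, $R$ is continuously differentiable and $R'=W-R^2$. The formula $(\operatorname{tr}\Theta(R))'=\operatorname{tr}(\Theta'(R)R')$ gives
$$
F'=\operatorname{tr}\big(\theta(R)(R^2-W)\big)\,.
$$
At a fixed point $x$, choose orthonormal eigenbases with $Re_i=r_ie_i$ and $Wf_j=w_jf_j$. Then (1.3) yields
$$
F'=\sum_{i,j}|\langle e_i,f_j\rangle|^2\,\theta(r_i)(r_i^2-w_j)\leq\sum_{i,j}|\langle e_i,f_j\rangle|^2g(w_j)=\operatorname{tr}g(W)\,.
$$
No commutation between $R$ and $W$ is needed.

We integrate this inequality between consecutive singular points and add the results. By (1.6),
$$
\int_0^L\operatorname{tr}g(W)\,dx\geq F(L-)-F(0+)+\sum_{0<x<L}m(x)\geq\sum_{0<x<L}m(x)\,.
$$
Together with (1.5), this proves the lemma. $\square$

To obtain (1.1), take $\theta(r)=\sqrt{t/\pi}\,e^{-tr^2}$. The elementary inequality $y\leq t^{-1}e^{ty-1}$, applied with $y=r^2-w$, gives
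$$
\theta(r)(r^2-w)\leq\frac{e^{-tw}}{e\sqrt{\pi t}}\,.
$$
This is (1.3), and (1.1) follows from Lemma 3.

In the transverse variable we use the Golden–Thompson inequality [16, Chapter 8]. It states that $\operatorname{Tr}e^{-(H+B)}\leq\operatorname{Tr}(e^{-H}e^{-B})$ for self-adjoint $H$ and $B$, if $e^{-H}$ is trace class and $B$ is bounded. The Dirichlet heat kernel of an interval is at most $(4\pi t)^{-1/2}$ on the diagonal. Hence, for every continuous Hermitian matrix potential $U$ on $[0,L]$ and with Dirichlet conditions,
$$
\operatorname{Tr}\exp\Big(-t\Big(-\frac{d^2}{dy^2}+U\Big)\Big)\leq\frac1{\sqrt{4\pi t}}\int_0^L\operatorname{tr}e^{-tU(y)}\,dy\,.\tag{1.7}
$$

*Proof of Theorem 1.* Fix $\lambda>0$. Let $\mathcal L\subset C_c^\infty(\Omega)$ be a finite-dimensional space such that
$$
\int|(-i\nabla-A)u|^2\,dx<\lambda\int|u|^2\,dx\,,\qquad 0\neq u\in\mathcal L\,.\tag{1.8}
$$
By the variational principle, the rank of the spectral projection on $(-\infty,\lambda)$ is the supremum of the dimensions of such spaces. We will show that $\dim\mathcal L\leq\lambda|\Omega|/2\pi$.

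The functions in $\mathcal L$ are supported in a common compact set $K\subset\Omega$. After a translation, $K$ lies in a square $Q=(0,L)^2$. On $\mathcal L$, the form in (1.8) depends continuously on $A|_K\in L^2(K)$. As the unit sphere of $\mathcal L$ is compact, we may replace $A$ by a smooth vector potential on $\mathbb R^2$ and retain (1.8). Put $\varphi(x)=\int_0^{x_1}A_1(s,x_2)\,ds$. Replacing $\mathcal L$ by $e^{-i\varphi}\mathcal L$ and $A$ by $A-\nabla\varphi$, we may further assume that $A_1=0$.

For $\kappa>0$, let $U(x)=\kappa\operatorname{dist}(x,K)$. For $x_1\in[0,L]$, consider the Dirichlet operator
$$
h(x_1)=\big(-i\partial_2-A_2(x_1,\cdot)\big)^2+U(x_1,\cdot)-\lambda\qquad\text{in }L^2(0,L)\,.
$$
Since $U$ vanishes on $K$, the form
$$
q[u]=\int_0^L\Big(\|\partial_1u(x_1,\cdot)\|^2+\big\langle u(x_1,\cdot),h(x_1)u(x_1,\cdot)\big\rangle\Big)\,dx_1
$$
is negative definite on $\mathcal L$. It is also continuous on $H^1_0(Q)$.

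Let $P_n$ be the orthogonal projection in the variable $x_2$ onto the span of $\sin(j\pi x_2/L)$, $1\leq j\leq n$. Expanding in a double sine series shows that $P_nu\to u$ in $H_0^1(Q)$ for every $u\in\mathcal L$. For large $n$, therefore, $P_n$ is injective on $\mathcal L$ and $q$ is negative definite on $P_n\mathcal L$.

Let $W(x_1)$ be the $n\times n$ matrix of the form of $h(x_1)$ in the normalised sine basis. It is Hermitian and continuous in $x_1$. On the range of $P_n$, the form $q$ is that of $-d^2/dx_1^2+W$ with Dirichlet conditions. Hence
$$
\dim\mathcal L\leq\nu(W)\,.
$$

By the min–max principle, the $j$-th eigenvalue of $W(x_1)$ is at least that of $h(x_1)$. On an interval, the vector potential $A_2(x_1,\cdot)$ is removed by a gauge transformation. Thus (1.7) gives
$$
\operatorname{tr}e^{-tW(x_1)}\leq\operatorname{Tr}e^{-th(x_1)}\leq\frac{e^{t\lambda}}{\sqrt{4\pi t}}\int_0^Le^{-tU(x_1,x_2)}\,dx_2\,.
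$$
Inserting this in (1.1), we obtain
$$
\dim\mathcal L\leq\frac{e^{t\lambda}}{2\pi e\,t}\int_Qe^{-t\kappa\operatorname{dist}(x,K)}\,dx\,.
$$
As $\kappa\to\infty$, the integral tends to $|K|\leq|\Omega|$. The choice $t=1/\lambda$ now gives $\dim\mathcal L\leq\lambda|\Omega|/2\pi$. Since $\lambda$ was arbitrary, the spectrum is discrete, and letting $\lambda\downarrow\lambda_k$ proves the inequality.

Optimality follows from homogeneous fields, as in [8]; we include a short proof. Fix $0<\delta<1/2$. By Vitali's covering theorem, $\Omega$ contains finitely many disjoint disks of total area at least $(1-\delta)|\Omega|$. Let the field be a constant $B>0$, and consider one of the disks, of radius $\rho$. After a translation and a gauge transformation, it is centred at the origin and $A=\frac B2(-x_2,x_1)$.

For $j\geq0$, let $f_j$ be the function $(x_1+ix_2)^je^{-B|x|^2/4}$, normalised in $L^2(\mathbb R^2)$. Then
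$$
(-i\nabla-A)^2f_j=Bf_j\,,\qquad\int|x|^2|f_j|^2\,dx=\frac{2(j+1)}B\,.
$$
Choose a smooth real radial function $\chi$, compactly supported in the disk and equal to one for $|x|\leq(1-\delta)\rho$. If $j+1\leq(1-2\delta)^2B\rho^2/2$, then Chebyshev's inequality gives
$$
\|\chi f_j\|^2\geq1-\Big(\frac{1-2\delta}{1-\delta}\Big)^2\geq\delta\,.
$$
For these $j$, an integration by parts yields
$$
\int|(-i\nabla-A)\chi f_j|^2\,dx=B\|\chi f_j\|^2+\int|\nabla\chi|^2|f_j|^2\,dx\leq\big(B+\delta^{-1}\|\nabla\chi\|_\infty^2\big)\|\chi f_j\|^2\,.
$$
The functions $\chi f_j$ have different angular momenta, so they are orthogonal both in $L^2$ and with respect to the form. Collecting them over all the disks, we find a constant $C$, independent of $B$, such that at least
$$
(1-2\delta)^2(1-\delta)\frac{B|\Omega|}{2\pi}-C
$$
eigenvalues lie in $[0,B+C]$. Letting $B\to\infty$ and then $\delta\to0$ shows that $2\pi$ cannot be increased. $\square$

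## 2. Proof of Theorem 2

Lemma 3 does not distinguish the internal degrees of freedom from the transverse ones, so it applies equally to matrix-valued coefficients. We first state the resulting bound for regular coefficients on a square $Q=(0,L)^2$.

**Proposition 4.** *Let $A_1,A_2$ be smooth and let $V$ be continuous on $\mathbb R^2$, all with values in the Hermitian $p\times p$ matrices. Let $\mathcal L\subset C_c^\infty(Q;\mathbb C^p)$ be a finite-dimensional space such that*
$$
\int\Big(|(-i\nabla-A)u|^2+\langle u,Vu\rangle\Big)\,dx<\lambda\int|u|^2\,dx\,,\qquad0\neq u\in\mathcal L\,.\tag{2.1}
$$
*Then, for every $t>0$,*
$$
\dim\mathcal L\leq\frac1{2\pi e\,t}\int_Q\operatorname{tr}e^{t(\lambda-V)}\,dx\,.
$$

We prove the proposition in Subsection 2.1, after deducing the theorem from it.

*Proof of Theorem 2.* We may assume that the integral in the theorem is finite. Let $\mathcal L\subset C_c^\infty(\Omega;\mathbb C^p)$ be a finite-dimensional space satisfying (2.1). As in Section 1, we may assume that its elements are supported in a compact set $K\subset\Omega\cap Q$ and that $A$ is smooth.

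For $\kappa>0$, define $V_\kappa=\min\{V,\kappa\}$ on $K$, by the functional calculus, and $V_\kappa=\kappa I$ outside $K$. This potential is bounded. It satisfies $V_\kappa\leq V$ on $K$, so (2.1) holds with $V_\kappa$ in place of $V$.

The mollifications of $V_\kappa$ converge to it boundedly and almost everywhere. They therefore satisfy (2.1) once the mollification parameter is small. Applying Proposition 4 to them and passing to the limit, we obtain
$$
\dim\mathcal L\leq\frac1{2\pi e\,t}\int_Q\operatorname{tr}e^{t(\lambda-V_\kappa)}\,dx\,.
$$
Since $V$ is bounded below, dominated convergence shows that this integral tends to $\int_K\operatorname{tr}e^{t(\lambda-V)}\,dx$ as $\kappa\to\infty$.

By the variational principle, this proves the asserted bound for the spectral projection on $(-\infty,\lambda)$. The bound is continuous in $\lambda$, so it also holds for $N(\lambda)$.

For optimality, take $V=0$, $t=1/\lambda$, and $A$ a scalar vector potential times the identity matrix. Both sides are then $p$ times the corresponding quantities in Theorem 1, whose constant is optimal. $\square$

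### 2.1. Proof of Proposition 4

Let $G$ solve $\partial_1G=iA_1G$ with $G(0,x_2)=I$. This matrix is smooth and unitary. The substitution $u=G\tilde u$ replaces the coefficients by
$$
\tilde A_1=0\,,\qquad\tilde A_2=G^*A_2G+iG^*\partial_2G\,,\qquad\tilde V=G^*VG\,.
$$
These are again Hermitian, and $\operatorname{tr}e^{-t\tilde V}=\operatorname{tr}e^{-tV}$. We may therefore assume that $A_1=0$.

Define the Dirichlet operators
$$
h(x_1)=\big(-i\partial_2-A_2(x_1,\cdot)\big)^2+V(x_1,\cdot)-\lambda\qquad\text{in }L^2((0,L);\mathbb C^p)\,.
$$
Let $W(x_1)$ be the $np\times np$ matrix obtained by restricting the form of $h(x_1)$ to the first $n$ sine modes in each component. The approximation argument of Section 1 applies without change and gives $\dim\mathcal L\leq\nu(W)$ for large $n$.

For fixed $x_1$, solving $\partial_2G=iA_2G$ removes $A_2$ from $h(x_1)$ and conjugates $V$ pointwise by a unitary matrix. The min–max principle and (1.7) thus yield
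$$
\operatorname{tr}e^{-tW(x_1)}\leq\operatorname{Tr}e^{-th(x_1)}\leq\frac1{\sqrt{4\pi t}}\int_0^L\operatorname{tr}e^{t(\lambda-V(x_1,x_2))}\,dx_2\,.
$$
Integrating in $x_1$ and applying (1.1) completes the proof. $\square$
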